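\documentclass[twoside,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{defn}{Definition}
\theoremstyle{definition}
\newtheorem*{rmq}{Remark}

\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\boW}{\mathcal{W}}
\newcommand{\boM}{\mathcal{M}}
\newcommand{\boA}{\mathcal{A}}
\DeclareMathOperator{\Ad}{Ad}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\hat}{\widehat}

\title{Local limit theorem for nilpotent extensions\\ of non uniformly expanding maps
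\footnote{\emph{keywords}: local limit theorem, Young towers, nilpotent groups, closed geodesics.
\emph{2020 Mathematics Subject Classification:} 37A40, 37A50, 37C35, 37D25, 37D40, 60B15.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a mixing local limit theorem for centered aperiodic H\"older cocycles over Young towers, with values in a nilpotent group which may be discrete or continuous. As a consequence, if a closed negatively curved manifold has a regular cover whose deck group has polynomial growth of degree $D$, then the number of closed geodesics of length at most $t$ which lift to closed geodesics is asymptotic to $Ce^{ht}/t^{1+D/2}$, and the geodesic flow of the cover mixes at the rate $t^{-D/2}$.
\end{abstract}

\section{Results}

\subsection{Introduction}

Consider a map $T$ preserving a probability measure $m$ on a space $X$, and a function $\psi$ from $X$ to a locally compact group $G$. The products
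\[
\psi_n=\psi\cdot(\psi\circ T)\cdots(\psi\circ T^{n-1})
\]
form a walk on $G$ with dependent steps. A local limit theorem gives the asymptotics of the probability that this walk is in a given compact set at time $n$. This estimate governs the extension $(x,g)\mapsto(Tx,g\psi(x))$: its recurrence, its mixing, and the number of its periodic orbits.

For abelian $G$, the theory is well developed. Perturbations of transfer operators give the result when there is a spectral gap \cite{GH,AD,SV}, and Gou\"ezel \cite{Gou} obtained it in Young towers with polynomial tails, using operator renewal sequences. Later work deals with flows \cite{DN}, asymptotic expansions \cite{FP} and stable limits \cite{MPT}. These proofs start from the Fourier transform on $G$, which reduces the question to a finite dimensional family of scalar perturbations of the transfer operator.

Nilpotent groups have infinite dimensional irreducible representations, and even the independent case is difficult. It is due to Alexopoulos \cite{Al1} for discrete groups. For connected groups it was settled by B\'enard and Breuillard \cite{BB1}, after \cite{Bre,DH,Hou}. For cocycles over chaotic maps, convergence in law at the macroscopic scale is closely related to the iterated invariance principle of Kelly and Melbourne \cite{KM}. We are not aware of a local limit theorem for general nilpotent groups in this setting, even over a subshift of finite type.

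This article proves such a theorem for centered cocycles over Young towers. It applies to all finitely generated nilpotent groups, all simply connected nilpotent Lie groups, and their products. For $G=\R$, the condition on the tails is the one of \cite{Gou}. For large groups a stronger condition is needed, and we find the optimal exponent. As an application, we count closed geodesics on covers of polynomial growth, in any dimension and in variable negative curvature.

The proof does not use representations. A typical orbit contains many places where a short piece of its itinerary can be exchanged for another one. Given everything else, these choices are almost independent. This is a form of the classical extraction of a Bernoulli part \cite{McD}, and local modifications of paths also appear in \cite{DH}. We study the resulting inhomogeneous walk in $L^2(G)$ by Nash's method \cite{Nash}, in the form developed for groups in \cite{CS,HS}. The method shows that a group element can be inserted at some time in the \emph{middle} of the walk at a small cost. The main point is to convert this into regularity of the law of $\psi_n$ up to a scale $n^{1/2-\alpha}$. A central limit theorem with a polynomial speed then concludes. The division into these two scales, and the use of Lindeberg's method for the larger one, follow \cite{Hou,BB1,BB2}.

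\subsection{Results in Young towers}

We use the symbolic description of the towers of \cite{You}. Let $I$ be a finite or countable alphabet, let $(\phi_i)_{i\in I}$ be positive integers with $\gcd(\phi_i)=1$, and let $B=I^\N$. Put $\phi(x)=\phi_{x_0}$ and
\[
X=\{(x,j): x\in B,\ 0\leq j<\phi(x)\}.
\]
We identify $B$ with the level $j=0$. The map $T$ raises $j$ by one, except at the top of a column, where it shifts $x$ and returns to $B$. The \emph{duration} of a word $w$ is the sum $\phi(w)$ of the $\phi_i$ over its letters, so that $T^{\phi(w)}(wy)=y$ for $y\in B$. The separation time $s$ of two points is the number of initial letters they share if they are on the same level, and $0$ otherwise. Fix $\tau\in(0,1)$, and let $C_\tau(X)$ be the space of bounded functions which are Lipschitz for $\tau^{s}$.

We call $(X,T,m)$ a \emph{Young tower} if $m$ is an invariant probability measure which charges all cylinders, and the jacobian $J_i$ of $y\mapsto iy$ satisfies $|\log J_i(y)-\log J_i(y')|\leq C\tau^{s(y,y')}$. We write $m[\phi>n]=m\{x\in B:\phi(x)>n\}$.

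Throughout, $G$ is a noncompact nilpotent Lie group of class at most $r$, not necessarily connected. We assume that there is a proper continuous homomorphism $\iota$, with cocompact image, from $G$ to a simply connected nilpotent Lie group $N$. This includes $G=N$, every infinite finitely generated nilpotent group (by Malcev's theorem), and products of such groups.

Identify $N$ with its Lie algebra $\gn$. Write $\gn=V_1\oplus\dots\oplus V_r$, where $V_i$ is a complement of the $(i+1)$-th term of the lower central series in the $i$-th term. For $x=\sum x^{(i)}$, put
\[
\delta_t x=\sum t^ix^{(i)},\qquad |x|=\max_i\|x^{(i)}\|^{1/i},\qquad D=\sum i\dim V_i .
\]
We use the same notations for $g\in G$, through $\iota$. The products $x\cdot_\epsilon y=\delta_\epsilon(\delta_{1/\epsilon}x\cdot\delta_{1/\epsilon}y)$ converge when $\epsilon\to0$ to a group law $*$, the graded law. Lebesgue measure on $\gn$ is a Haar measure for all these laws. The Haar measure of $G$ is normalized by
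\begin{equation}
\label{weil}
\int_N f=\int_{N/\iota(G)}\int_G f(x\,\iota(g))\dd g\dd x,
\end{equation}
where $\dd x$ is the invariant probability measure.

Let $U_\epsilon$ be the closed ball of radius $\epsilon$ around $e$ in the identity component of $G$, for a left invariant Riemannian metric. It is $\{e\}$ if $G$ is discrete. A map $\psi:X\to G$ is \emph{H\"older} if its range is relatively compact and $\psi(x)^{-1}\psi(y)\in U_{C\tau^{s(x,y)}}$ whenever $s(x,y)$ is large enough. It is \emph{centered} if $\eta:=\psi^{(1)}$ has zero integral. In this case, put
\begin{align*}
\Sigma&=\int\eta\otimes\eta+\sum_{k\geq1}\int\bigl(\eta\otimes\eta\circ T^k+\eta\circ T^k\otimes\eta\bigr),\\
\mathbf b&=\int\psi^{(2)}+\frac12\sum_{k\geq1}\int[\eta,\eta\circ T^k]^{(2)} .
\end{align*}
Let $(W_t)$ be the left invariant diffusion on $(\gn,*)$ starting from $0$, with generator $\frac12\sum\Sigma_{ij}X_iX_j+X_{\mathbf b}$. Here $(X_i)$ is a basis of $V_1$, and vectors are seen as left invariant vector fields.

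\begin{thm}[central limit theorem with speed]
\label{CLT}
Assume that $m[\phi>n]=O(n^{-\beta})$ with $\beta>2$, and let $\psi$ be H\"older and centered. There is $c>0$ with the following property. For $u\in C_\tau(X)$ and $v\in L^\infty(X)$, there is $C$ such that every bounded Lipschitz function $f$ on $\gn$ satisfies
\[
\left|\int u\cdot v\circ T^n\cdot f(\delta_{1/\sqrt n}\psi_n)\dd m-\int u\int v\ \E f(W_1)\right|\leq C n^{-c}\norm{f}_{\rm Lip},
\]
where $\norm{f}_{\rm Lip}$ is the sum of the supremum norm and the Lipschitz constant.
\end{thm}

For the local theorem, the only obstructions come from characters.

\begin{defn}
The map $\psi$ is \emph{periodic} if there are a nontrivial character $\chi:G\to S^1$, a constant $z\in S^1$ and a continuous $\omega:X\to S^1$ with $\chi\circ\psi=z\,\omega\circ T/\omega$. It is \emph{aperiodic} if there are none.
\end{defn}

\begin{thm}[local limit theorem]
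\label{LLT}
Assume that $m[\phi>n]=O(n^{-\beta})$ with
\[
\beta>\max(2,\ 1+D/2).
\]
Let $\psi:X\to G$ be H\"older, centered and aperiodic. Then $W_1$ has a positive continuous density $p$. For all $u\in C_\tau(X)$, $v\in L^\infty(X)$ and $F\in C_c(G)$,
\[
\sup_{g\in G}\left|n^{D/2}\int u\cdot v\circ T^n\cdot F(\psi_ng^{-1})\dd m
-p(\delta_{1/\sqrt n}\,g)\int u\int v\int_G F\right|\to0 .
\]
\end{thm}

For instance, if $G$ is discrete, then $m\{\psi_n=g\}\sim Cn^{-D/2}$ for every fixed $g$, with $C>0$ independent of $g$. We do not treat non centered cocycles, whose scaling is different \cite{BB2}.

\begin{rmq}
The exponent $1+D/2$ cannot be lowered. Suppose that $m[\phi>n]\asymp n^{-\beta}$ with $2<\beta\leq1+D/2$, and that $\psi=e$ outside $B$. Take $g=e$, $v=1$, $F\geq0$ with $F(e)=1$, and let $u$ be the indicator of the levels above $k$. For $n\geq k$, the points of these levels which stay out of $B$ until time $n$ have measure at least $cn^{1-\beta}\geq cn^{-D/2}$, with $c$ independent of $k$. They satisfy $\psi_n=e$. Since $\int u\to0$ when $k\to\infty$, the conclusion of the theorem fails for large $k$.
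\end{rmq}

\subsection{Applications}

\subsubsection*{Non uniformly expanding maps}

Theorem \ref{LLT} applies to a H\"older cocycle over any map which is modelled by a tower, as soon as the cocycle is centered and its lift to the tower is aperiodic. The examples of \cite[Section 1.3]{Gou} are of this type. For the Viana maps every $\beta$ is allowed, hence every group $G$. For the intermittent map with exponent $\gamma$ at the neutral fixed point, $\beta=1/\gamma$, and the condition is $\gamma<\min(1/2,2/(D+2))$.

\subsubsection*{Covers of negatively curved manifolds}

\begin{thm}
\label{geod}
Let $\boM$ be a closed Riemannian manifold of negative sectional curvature, and let $h$ be the topological entropy of its geodesic flow. Let $\hat\boM\to\boM$ be a connected regular cover whose deck group $\Gamma$ has polynomial growth of degree $D\geq1$.
\begin{enumerate}
\item Let $\pi(t)$ be the number of primitive closed geodesics of $\boM$ of length at most $t$ which lift to closed geodesics of $\hat\boM$. There is $C>0$ such that
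\[
\pi(t)\sim C\,\frac{e^{ht}}{t^{1+D/2}} .
\]
\item Let $\hat\mu$ be the lift to the unit tangent bundle $S\hat\boM$ of the Liouville measure or of the measure of maximal entropy. There is $C>0$ such that the geodesic flow $(g_t)$ satisfies, for all $f_1,f_2\in C_c(S\hat\boM)$,
\[
t^{D/2}\int f_1\cdot f_2\circ g_t\dd\hat\mu\to C\int f_1\dd\hat\mu\int f_2\dd\hat\mu\qquad(t\to+\infty).
\]
\end{enumerate}
\end{thm}

For abelian $\Gamma$, the first statement is the classical counting of geodesics in a homology class \cite{PS,KS,Lal,Pol}, and the second one can be found in \cite{OP,DNP}. For amenable $\Gamma$, the exponential growth rate of $\pi(t)$ is known, see \cite{DS}. The closest result we know is the preprint \cite{Kat}, where Katsuda treats nilpotent covers of surfaces of constant curvature using representation theory and the trace formula.

Section \ref{sec_prelim} collects estimates on towers and on groups. Section \ref{sec_abstract} contains an abstract result on products of independent variables. In Section \ref{sec_key}, we apply it in the tower to get the key estimate, Theorem \ref{key}. The three theorems above are proved in Sections \ref{sec_CLT}, \ref{sec_LLT} and \ref{sec_geod}. An algebraic proposition is postponed to Appendix \ref{app}.

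\section{Preliminaries}
\label{sec_prelim}

The letters $C$ and $c$ denote positive constants which may change from one line to the next.

\subsection{Estimates in the group}

By the Campbell--Hausdorff formula,
\begin{equation}
\label{BCH}
(xy)^{(i)}=x^{(i)}+y^{(i)}+P_i(x,y),
\end{equation}
where $P_i$ is a polynomial in the layers below $i$. Each of its monomials involves both $x$ and $y$, and has weight at most $i$. Moreover $1+|x|$ is comparable to $1+d(e,x)$ for a left invariant Riemannian distance $d$ on $N$ \cite{Gui}. Hence
\begin{equation}
\label{triangle}
|x_1\cdots x_k|\leq C\sum_j(1+|x_j|).
\end{equation}
The $i$-th layer of $axa^{-1}=\Ad(a)x$ has norm at most $C\sum_{j\leq i}(1+|a|)^{i-j}|x|^j$. Therefore
\begin{equation}
\label{conj}
|axa^{-1}|\leq C(1+|x|)^{1/r}(1+|x|+|a|)^{1-1/r}.
\end{equation}

On the Lie algebra of $G$, any product of $r$ operators $\Ad(g)-1$ vanishes. Thus, conjugation by a product of $k$ elements of a fixed compact set sends $U_\epsilon$ into $U_{Ck^r\epsilon}$. By telescoping, if the $a_t$ belong to a fixed compact set and $b_t\in a_tU_{\epsilon_t}$, then
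\begin{equation}
\label{telescope}
(a_0\cdots a_{k-1})^{-1}\,b_0\cdots b_{k-1}\in U_{\epsilon},\qquad \epsilon=C\sum_{t<k}(k-t)^r\epsilon_t .
\end{equation}

We will need finite sets whose words fill $G$ efficiently, even after a conjugation. Words in a family $S$ may use the inverses of its elements.

\begin{defn}
A family $S$ of at most $A$ elements of $G$ is \emph{$(\epsilon,A)$-spreading} if it has the two following properties.
\begin{itemize}
\item[(S1)] If $1\leq\rho\leq L$, $|\gamma|\leq\rho$ and $|a|\leq L$, with $\gamma,a\in G$, then there is a word $\lambda$ in $S$ of length at most $A\rho^{1/r}L^{1-1/r}$ such that $a\lambda a^{-1}\in U_\epsilon\gamma$.
\item[(S2)] For every integer $R\geq1$, there is a collection of $R^D$ words in $S$ of length at most $AR$ such that, for all $a,b\in G$, at most $A$ of them lie in $aU_1b$.
\end{itemize}
\end{defn}

\begin{prop}
\label{spreading}
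Let $H$ be a subset of $G$ which is not contained in the kernel of a nontrivial character, and let $\epsilon>0$. There are finitely many $s_\nu^0\in H$, and constants $\epsilon',A>0$, such that every family $(s_\nu)$ with $s_\nu\in s_\nu^0U_{\epsilon'}$ is $(\epsilon,A)$-spreading.
\end{prop}

The proof is given in Appendix \ref{app}.

\subsection{Estimates in the tower}

We assume from now on that $m[\phi>n]=O(n^{-\beta})$ with $\beta>2$, and that $\psi$ is H\"older and centered. Let $J_w$ be the jacobian of $y\mapsto wy$. Uniformly in the word $w$,
\begin{equation}
\label{distortion}
|\log J_w(y)-\log J_w(y')|\leq C\tau^{s(y,y')}.
\end{equation}
Let $\hat T$ be the transfer operator of $T$. For $f\in C_\tau(X)$ and $k\geq0$,
\begin{equation}
\label{decay}
\|\hat T^kf\|_{C_\tau}\leq C\norm{f}_{C_\tau},\qquad
\Bigl\|\hat T^kf-\int f\Bigr\|_{L^1}\leq C(1+k)^{1-\beta}\norm{f}_{C_\tau}.
\end{equation}
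The first bound follows from \eqref{distortion}, and the second one is Young's theorem \cite{You}. If $\int f=0$, then by \cite{GM}
\begin{equation}
\label{moments}
\Bigl\|\sum_{k<n}f\circ T^k\Bigr\|_{L^q}\leq C\sqrt n\qquad\text{for }2\leq q<2(\beta-1).
\end{equation}

\begin{lem}
\label{maximal}
Let $q\in(2,3]$ with $q<2(\beta-1)$. For $n\geq2$,
\[
\Bigl\|\max_{t\leq n}|\psi_t|\Bigr\|_{L^q}\leq C\sqrt{n\log n}.
\]
\end{lem}

\begin{proof}
Take first for $n$ a power of $2$, and apply \eqref{BCH} to $\psi_{2n}=\psi_n\cdot\psi_n\circ T^n$. The first layer is controlled by \eqref{moments}. For the second one,
\[
\|\psi_{2n}^{(2)}\|_{L^{q/2}}\leq2\|\psi_n^{(2)}\|_{L^{q/2}}+Cn,
\]
which gives $\|\psi_n^{(2)}\|_{L^{q/2}}\leq Cn\log n$. For $i\geq3$, put $e_i(n)=\int\|\psi_n^{(i)}\|^{q/i}$. As $q/i\leq1$, an induction on $i$ gives $e_i(2n)\leq2e_i(n)+C(n\log n)^{q/2}$. Since $q>2$, this implies $e_i(n)\leq C(n\log n)^{q/2}$.

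Any interval $[0,t)$ is a union of dyadic intervals of distinct lengths. By \eqref{triangle}, the norm in the statement is thus at most $C\sum_{2^k\leq n}(n2^{-k})^{1/q}(2^k(k+1))^{1/2}\leq C\sqrt{n\log n}$.
\end{proof}

\section{An abstract result}
\label{sec_abstract}

Fix $\epsilon$ and $A$. Let $\xi_1,\dots,\xi_M$ be independent random elements of $G$, with $M\geq9$. We assume, for every $j$, that
\begin{itemize}
\item[(a)] $\xi_j$ takes each of its values with probability at least $1/A$, and $e$ is one of them;
\item[(b)] there is an $(\epsilon,A)$-spreading family $S_j$ whose elements have the form $\xi^{-1}\xi'$, where $\xi$ and $\xi'$ are values of $\xi_j$.
\end{itemize}
Let $g_0,\dots,g_M$ be arbitrary elements of $G$, and put
\[
a_j=g_0\xi_1g_1\cdots g_{j-1}\xi_j,\qquad b_j=g_j\xi_{j+1}\cdots\xi_Mg_M,\qquad Z=a_jb_j .
\]
Given nonnegative $F_1,F_2\in C_c(G)$, define
\begin{equation}
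\label{defF}
F(z)=\int_GF_1(y)F_2(yz)\dd y.
\end{equation}
Define $F^+$ and $F^-$ by the same formula, with $F_1(y)$ replaced respectively by the maximum and the minimum of $F_1$ on $yU_\epsilon$. Since $G$ is unimodular,
\begin{equation}
\label{sandwich}
F^-(z)\leq F(z')\leq F^+(z)\qquad\text{for }z'\in U_\epsilon z.
\end{equation}
Moreover, $\int F^\pm\to\int F$ when $\epsilon\to0$.

\begin{thm}
\label{abstract}
For every compact set $Q\subset G$,
\begin{equation}
\label{concentration}
\PP(Z\in Q)\leq CM^{-D/2}.
\end{equation}
If $1\leq\rho\leq L$, $R\geq2$ and $|\gamma|\leq\rho$, then
\begin{equation}
\label{comparison}
\E F^-(\gamma Z)-\mathcal E\leq\E F(Z)\leq\E F^+(\gamma Z)+\mathcal E,
\end{equation}
where
\[
\mathcal E=CM^{-D/2}\left(\frac R{\sqrt M}+\frac{\rho^{1/r}L^{1-1/r}}R+\PP\Bigl(\max_j|a_j|>L\Bigr)\right).
\]
The constants depend only on $G$, $\epsilon$, $A$, $Q$, $F_1$ and $F_2$.
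\end{thm}

In particular, the constants do not depend on the $g_j$. In the rest of this section, $\norm{\cdot}$ is the norm of $L^2(G)$, and $\nabla_Sf=\max_{s\in S}\norm{f(\cdot\,s)-f}$. A word $\lambda$ of length $l$ in $S$ satisfies $\norm{f(\cdot\,\lambda)-f}\leq l\,\nabla_Sf$.

\subsection{Energy estimates}

\begin{lem}
\label{nash}
Let $F_0\in C_c(G)$ be nonnegative, and let $f(x)=\E F_0(x\zeta)$ for some random element $\zeta$ of $G$. If $S$ is $(\epsilon,A)$-spreading, then $\norm{f}^{1+2/D}\leq C\nabla_Sf$, where $C$ does not depend on $\zeta$ or $S$.
\end{lem}

\begin{proof}
Let $\bar f(x)$ be the average of $f(x\lambda)$ over the $R^D$ words of (S2). The support of $F_0$ is covered by finitely many translates of $U_1$. Hence, for given $x$ and $\zeta$, it contains $x\lambda\zeta$ for a bounded number of these words, and $\bar f\leq CR^{-D}$. As $\int\bar f=\int F_0$, we get
\[
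\norm f\leq\|\bar f\|+\|f-\bar f\|\leq CR^{-D/2}+AR\,\nabla_Sf .
\]
Since $\norm f\leq\norm{F_0}$, we can choose an integer $R\leq C'\norm f^{-2/D}$ for which the first term is at most $\norm f/2$.
\end{proof}

Put $f_j(x)=\E F_1(xa_j^{-1})$ and $f'_j(x)=\E F_2(xb_j)$. By independence, for every $\lambda\in G$,
\begin{equation}
\label{pairing}
\E F(a_j\lambda b_j)=\int_Gf_j(x)f'_j(x\lambda)\dd x .
\end{equation}

\begin{lem}
\label{energy}
For $1\leq j<M$, we have $\norm{f_j}^2\leq Cj^{-D/2}$ and $\|f'_j\|^2\leq C(M-j)^{-D/2}$. Moreover,
\begin{equation}
\label{dissipation}
(\nabla_{S_j}f'_j)^2\leq C\bigl(\|f'_j\|^2-\|f'_{j-1}\|^2\bigr).
\end{equation}
\end{lem}

\begin{proof}
Let $\zeta$ be $\xi_j$ or $\xi_j^{-1}$, and let $\zeta'$ be an independent copy of $\zeta$. For $f\in L^2(G)$,
\[
\norm f^2-\norm{\E f(\cdot\,\zeta)}^2=\tfrac12\,\E\norm{f(\cdot\,\zeta)-f(\cdot\,\zeta')}^2 .
\]
By (a), this is at least $c\norm{f(\cdot\,\xi)-f}^2$ for every value $\xi$ of $\xi_j$. By (b), it is at least $c(\nabla_{S_j}f)^2$.

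Since $f'_{j-1}(x)=\E f'_j(xg_{j-1}\xi_j)$, this proves \eqref{dissipation}. With Lemma \ref{nash}, we obtain $\|f'_{j-1}\|^2\leq\|f'_j\|^2-c\|f'_j\|^{2+4/D}$. In the same way, $f_j=\E f(\cdot\,\xi_j^{-1})$ with $f=f_{j-1}(\cdot\,g_{j-1}^{-1})$ (and $a_0=e$), so that $\norm{f_j}^2\leq\norm{f_{j-1}}^2-c\norm{f_{j-1}}^{2+4/D}$. Finally, a positive sequence with $E_{k+1}\leq E_k-cE_k^{1+2/D}$ satisfies $E_{k+1}^{-2/D}\geq E_k^{-2/D}+2c/D$.
\end{proof}

\subsection{Proof of Theorem \ref{abstract}}

For \eqref{concentration}, choose $F_1$ and $F_2$ such that $F\geq1_Q$. Then apply the Cauchy--Schwarz inequality to \eqref{pairing}, with $\lambda=e$ and $j=\lfloor M/2\rfloor$.

We turn to \eqref{comparison}. Summing \eqref{dissipation} over $M/3\leq j\leq2M/3$, we find such a $j$ with $(\nabla_{S_j}f'_j)^2\leq CM^{-1-D/2}$. Fix it, and write $a=a_j$ and $b=b_j$. By \eqref{pairing}, every word $\lambda$ in $S_j$ of length at most $R$ satisfies
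\begin{equation}
\label{insert}
|\E F(a\lambda b)-\E F(ab)|\leq CRM^{-1/2-D/2}.
\end{equation}
The choice of $j$ involves neither $F_1$ nor $g_0$. Hence \eqref{insert} also holds for the functions $F^\pm(\gamma\,\cdot)$. Moreover, \eqref{concentration} applied to the factors of $b$ gives
\begin{equation}
\label{supbound}
\sup_{x\in G}\E F^+(xb)\leq CM^{-D/2}.
\end{equation}

The element that we want to insert depends on $a$, so that \eqref{insert} does not apply to it. We first insert a random word whose law is almost invariant. Let $\mathbb F$ be the free nilpotent group of class $r$ on the family $S_j$. It maps to $G$. Let $\kappa$ be the probability measure on $\mathbb F$ proportional to $(R-\operatorname{length}(\lambda))_+$. The cardinality of the ball of radius $R$ in $\mathbb F$ is comparable to a power of $R$ \cite{Gui}. Therefore, translation by a generator moves $\kappa$ by at most $C/R$ in $\ell^1$, and
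\begin{equation}
\label{folner}
\sum_\lambda|\kappa(\lambda_0^{-1}\lambda)-\kappa(\lambda)|\leq C\operatorname{length}(\lambda_0)/R\qquad(\lambda_0\in\mathbb F).
\end{equation}

For each value of $a$ with $|a|\leq L$, let $\lambda_a$ be given by (S1), so that $a\lambda_aa^{-1}\in U_\epsilon\gamma$. Writing $\approx$ for equality up to $O(\mathcal E)$, we have
\[
\E F(ab)\approx\sum_\lambda\kappa(\lambda)\,\E F(a\lambda b)
\approx\sum_\lambda\kappa(\lambda)\,\E\bigl[1_{|a|\leq L}F(a\lambda_a\lambda b)\bigr].
\]
The first step is \eqref{insert}. The second one follows from \eqref{supbound} and \eqref{folner}, after conditioning on $a$. Now $a\lambda_a\lambda b\in U_\epsilon\,\gamma a\lambda b$. By \eqref{sandwich}, the last sum lies between the two quantities
\[
\sum_\lambda\kappa(\lambda)\,\E\bigl[1_{|a|\leq L}F^\pm(\gamma a\lambda b)\bigr]
\approx\sum_\lambda\kappa(\lambda)\,\E F^\pm(\gamma a\lambda b)\approx\E F^\pm(\gamma ab),
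\]
where we used \eqref{supbound} and then \eqref{insert}. \qed

\section{The key estimate}
\label{sec_key}

In this section, the assumptions of Theorem \ref{LLT} are in force, and $\epsilon>0$ is fixed. We first produce spreading families from the aperiodicity. Then we show that, given most of the itinerary, $\psi_n$ is very close to a product of the kind studied in Section \ref{sec_abstract}.

\subsection{Exchanging words}

For a word $w$ and $y\in B$, write $\Psi(w,y)=\psi_{\phi(w)}(wy)$. Thus $\Psi(ww',y)=\Psi(w,w'y)\Psi(w',y)$. We say that a word $c=i_l\cdots i_2i_1$ is \emph{$K$-tame} if $\phi_{i_t}\leq Kt$ for all $t$. If $c$ is $K$-tame and $s(y,y')\geq k$ with $k$ large, \eqref{telescope} gives
\begin{equation}
\label{tame}
\Psi(c,y)^{-1}\Psi(c,y')\in U_{C_K\tau^k},
\end{equation}
because $\sum_tKt\,(Kt^2)^r\tau^{t}$ is finite.

Fix a letter $o$, and let $x_*=ooo\cdots$. The function $H_k(y)=\Psi(o^k,x_*)^{-1}\Psi(o^k,y)$ satisfies $H_{k+1}(y)\in U_{Ck^r\tau^k}H_k(y)$ for large $k$. Hence it converges to a continuous function $H:B\to G$. Put $\Theta(w)=H(wx_*)\Psi(w,x_*)$. For two words $w$ and $w'$ of the same duration, put
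\[
\Delta(w,w')=\Theta(w)^{-1}\Theta(w')=\lim_{k\to\infty}\Psi(o^kw,x_*)^{-1}\Psi(o^kw',x_*).
\]

\begin{lem}
\label{aperiodic}
No nontrivial character of $G$ is equal to $1$ on all the elements $\Delta(w,w')$.
\end{lem}

\begin{proof}
Let $\chi$ be a character which is equal to $1$ on all of them. Then $\chi(\Theta(w))$ only depends on $\phi(w)$. Let $\omega=\chi\circ H$. For a letter $i$, the continuous function
\[
\theta_i(y)=\omega(iy)\chi(\Psi(i,y))/\omega(y)
\]
takes the value $\chi(\Theta(iw))/\chi(\Theta(w))$ at $y=wx_*$. This value only depends on $\phi(w)$. Since $\gcd(\phi_i)=1$, any two words can be extended to words of the same duration. Hence $\theta_i$ is a constant.

It follows that $\chi(\Theta(w))$ is the product of the $\theta_i$ over the letters of $w$. As this only depends on $\phi(w)$, it defines a morphism on the semigroup of durations, which contains all large integers. Thus $\theta_i=z^{\phi_i}$ for some $z\in S^1$. Extend $\omega$ to $X$ by $\omega(x,j)=\omega(x)\chi(\psi_j(x))z^{-j}$. Then $\chi\circ\psi=z\,\omega\circ T/\omega$, and $\chi$ is trivial by aperiodicity.
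\end{proof}

Let $m_B$ be the normalized restriction of $m$ to $B$. We fix $K$ such that $\sum_{t\geq1}m_B[\phi>Kt]\leq1/2$. Since $m_B$ is invariant under the shift, the first $l$ letters of a point form a $K$-tame word with probability at least $1/2$, for every $l$.

\begin{lem}
\label{words}
There are $A$, $k$, and a finite set $\boW$ of words of the same duration, with the following property. For every $K$-tame word $c$ and every $y\in B$ starting with $o^k$, the elements $\Psi(cw,y)^{-1}\Psi(cw',y)$, for $w,w'\in\boW$, contain an $(\epsilon,A)$-spreading family.
\end{lem}

\begin{proof}
By Lemma \ref{aperiodic} and Proposition \ref{spreading}, there are finitely many pairs $(w_\nu,w'_\nu)$ such that every $\epsilon'$-perturbation of the family $\Delta(w_\nu,w_\nu')$ is $(\epsilon,A)$-spreading. Choose words $c_\nu$ such that $\phi(c_\nu w_\nu)$ does not depend on $\nu$. Let $\boW$ consist of the words $c_\nu o^kw_\nu$ and $c_\nu o^kw_\nu'$, where $k$ is to be chosen.

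The words $cc_\nu$, $o^kw_\nu$ and $o^kw'_\nu$ are $K'$-tame, for some $K'$ independent of $c$ and $k$. Apply \eqref{tame} to $cc_\nu$, and conjugate by $\Psi(o^kw_\nu,y)$. We get
\[
\Psi(cc_\nu o^kw_\nu,y)^{-1}\Psi(cc_\nu o^kw'_\nu,y)\in U_{Ck^r\tau^k}\,\Psi(o^kw_\nu,y)^{-1}\Psi(o^kw_\nu',y).
\]
By \eqref{tame} again, replacing $y$ by $x_*$ on the right multiplies each $\Psi$ on its right by an element of $U_{C\tau^k}$. Hence the left hand side tends to $\Delta(w_\nu,w'_\nu)$ when $k\to\infty$, uniformly in $c$ and $y$.
\end{proof}

\subsection{Conditioning}

Let $l$ be the duration of the words of $\boW$. None of these words is a proper prefix of another, and they have at most $l$ letters. For large $n$, put
\[
h_n=\lceil(\log n)^2\rceil,\qquad M=\lfloor n/(\log n)^3\rfloor .
\]
We say that a quantity is \emph{negligible} if it is $O(n^{-A'})$ for every $A'$. This is the case of $\tau^{h_n}$.

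Read the itinerary of a point of $X$ from its second letter on, and perform successive trials. A trial is a \emph{success} if the unread part begins with $cwo^k$, where $c$ is a $K$-tame word of $h_n$ letters and $w\in\boW$. After a success, we move past $cwo^k$. After a failure, we move past $h_n+l+k$ letters. In both cases, the outcome only depends on the letters we have moved past. Let $E_n$ be the set of points whose orbit completes the $M$-th success by time $n$.

\begin{lem}
\label{En}
We have $m(X\setminus E_n)=o(n^{-D/2})$.
\end{lem}

\begin{proof}
By \eqref{distortion} and the choice of $K$, each trial succeeds with probability at least $c>0$, given the previous ones. Outside a set of measure $O(e^{-c'M})$, the first $M$ successes thus occur within $2M/c$ trials. These trials use $O(Mh_n)=o(n)$ letters. By \eqref{moments} applied to $1_B-m(B)$, the orbit visits $B$ at least $m(B)n/2$ times before time $n$, outside a set of measure $O(n^{-q/2})$ for any $q<2(\beta-1)$. As $\beta-1>D/2$, we can take $q>D$.
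\end{proof}

For $x\in E_n$, let $c_jw_jo^k$ be the word read at the $j$-th success. Replacing $w_1,\dots,w_M$ by other words of $\boW$ changes neither the outcomes of the trials nor the times at which they occur. In this way, $E_n$ is partitioned into finite \emph{classes}, each of them identified with $\boW^M$. The point $T^nx$ is constant on each class, and a function of $C_\tau(X)$ is constant there up to a negligible error.

\begin{lem}
\label{model}
On each class, there is a product probability measure $\PP$ on $\boW^M$ whose total variation distance to the conditional measure of $m$ is negligible. There are also $g_j\in G$ and variables $\xi_j=\xi_j(w_j)$, satisfying {\rm(a)} and {\rm(b)} under $\PP$, such that
\[
\psi_n\in U_{\epsilon_n}Z,\qquad\max_j|a_j|\leq C\Bigl(1+\max_{t\leq n}|\psi_t|\Bigr),
\]
where $\epsilon_n$ is negligible. All the constants are uniform in $n$ and in the class.
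\end{lem}

\begin{proof}
Fix $w_0\in\boW$, and let $\bar x$ be the point of the class with $w_j=w_0$ for all $j$. Let $y_j\in B$ be the point reached by $\bar x$ at the end of its $j$-th word $w_0$. It starts with $o^k$. For any $x$ in the class, the point reached by $x$ at the same time shares at least $h_n$ letters with $y_j$, because $c_{j+1}$ comes before $w_{j+1}$. For $j=M$, it is equal to $y_M$.

Cut the orbit of $x$ up to time $n$ at the beginning and at the end of each word $c_jw_j$. Compare the piece $c_jw_j$ with the orbit of $c_jw_jy_j$, and each of the other pieces with the corresponding piece of the orbit of $\bar x$. At all times, the points that we compare share at least $h_n$ letters.

The conditional measure of $x$ in its class is proportional to the inverse of the jacobian of $T^n$ at $x$. By \eqref{distortion}, up to a factor $\exp(O(M\tau^{h_n}))$, it is therefore proportional to $\prod_jJ_{c_jw_j}(y_j)$. This defines $\PP$. Since $J_{cw}(y)=J_c(wy)J_w(y)$ and $\boW$ is finite, \eqref{distortion} shows that each choice of $w_j$ has a probability bounded from below.

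Put $\xi_j=\Psi(c_jw_0,y_j)^{-1}\Psi(c_jw_j,y_j)$. Let $g_0,\dots,g_M$ be the products of $\psi$ along the orbit of $\bar x$, between the times $0$, the ends of the successive words $w_0$, and $n$. Then $Z$ is exactly the product of $\psi$ along the comparison pieces. Condition (a) holds after increasing $A$, and (b) is Lemma \ref{words}. By \eqref{telescope} and one more conjugation, $\psi_n\in U_{\epsilon_n}Z$ with $\epsilon_n=Cn^{2r+1}\tau^{h_n}$. The same argument compares $a_j$ to $\psi_t$, where $t$ is the time at which $w_j$ ends.
\end{proof}

\subsection{The key estimate}

Let $\Phi\geq0$ be a smooth function on $\gn$, supported in $\{|x|\leq1\}$, with integral $1$. For $\rho\geq1$, put $\Phi_\rho(x)=\rho^{-D}\Phi(\delta_{1/\rho}x)$. By \eqref{BCH}, for $y$ in a compact subset of $N$,
\begin{equation}
\label{kernel}
|\Phi_\rho(yx)-\Phi_\rho(x)|+|\Phi_\rho(xy)-\Phi_\rho(x)|\leq C\rho^{-D-1}1_{|x|\leq C\rho}.
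\end{equation}
By \eqref{weil}, the set $\{g\in G:|g|\leq C\rho\}$ has measure $O(\rho^D)$. Then \eqref{weil} and \eqref{kernel} give $\int_G\Phi_\rho=1+O(1/\rho)$.

\begin{thm}
\label{key}
Let $0<\alpha<1/(2D+2)$ and $\rho=n^{1/2-\alpha}$. Let $u\in C_\tau(X)$ and $v\in L^\infty(X)$ be nonnegative, and let $F$ be given by \eqref{defF} with $F_1$ smooth. Put
\[
I_n(g)=\int u\cdot v\circ T^n\cdot\Phi_\rho(g\psi_n^{-1})\dd m .
\]
Then, uniformly in $g\in G$,
\[
I_n(g)\int F^--o(n^{-D/2})\leq\int u\cdot v\circ T^n\cdot F(\psi_ng^{-1})\dd m\leq I_n(g)\int F^++o(n^{-D/2}).
\]
\end{thm}

\begin{proof}
By Lemma \ref{En}, we may restrict all the integrals to $E_n$. Fix a class. Apply Theorem \ref{abstract} to $Zg^{-1}$, which amounts to changing $g_M$ and leaves the $a_j$ unchanged. We take
\[
L=n^{1/2+\alpha/(2r)},\qquad R=n^{1/2-\alpha/(4r)} .
\]
Then $R/\sqrt M$ and $\rho^{1/r}L^{1-1/r}/R$ are $O(n^{-c})$. By Lemmas \ref{model} and \ref{maximal}, the average of $\PP(\max|a_j|>L)$ over the classes is also $O(n^{-c})$. As $M$ and $n$ only differ by a logarithmic factor, the average of $\mathcal E$ is $o(n^{-D/2})$.

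Integrate \eqref{comparison} against $\Phi_\rho(\gamma)\dd\gamma$. The total mass $1+O(1/\rho)$ of this measure creates an error $O(M^{-D/2}/\rho)$, by \eqref{concentration}. Using \eqref{kernel} twice, and $\psi_n\in U_{\epsilon_n}Z$, we have
\begin{align*}
\int_GF^\pm(\gamma Zg^{-1})\Phi_\rho(\gamma)\dd\gamma&=\int_GF^\pm(y)\Phi_\rho(ygZ^{-1})\dd y\\
&=\Phi_\rho(g\psi_n^{-1})\int F^\pm+O(\rho^{-D-1}).
\end{align*}
The choice of $\alpha$ gives $\rho^{-D-1}=o(n^{-D/2})$. Since $F_1$ is smooth, $F(Zg^{-1})-F(\psi_ng^{-1})$ is negligible. So are the errors made when replacing $\PP$ by the conditional measure of $m$, and $u$ by a constant on the class. It remains to multiply by $u\cdot v\circ T^n$ and to integrate over the classes.
\end{proof}

\section{Proof of the central limit theorem with speed}
\label{sec_CLT}

In this section we replace $\psi$ by $\iota\circ\psi$, and we fix $q$ as in Lemma \ref{maximal}. We start with the conditional moments of the first two layers.

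\begin{lem}
\label{twomoments}
There is $c_1>0$ such that, for all $l\geq1$, we have $\|\hat T^l\psi_l^{(1)}\|_{L^1}\leq C$ and
\[
\|\hat T^l(\psi_l^{(1)}\otimes\psi_l^{(1)})-l\Sigma\|_{L^1}+\|\hat T^l\psi_l^{(2)}-l\mathbf b\|_{L^1}\leq Cl^{1-c_1}.
\]
\end{lem}

\begin{proof}
We have $\psi_l^{(1)}=\sum_{t<l}\eta\circ T^t$ and
\[
\psi_l^{(2)}=\sum_{t<l}\psi^{(2)}\circ T^t+\frac12\sum_{t<t'<l}[\eta\circ T^t,\eta\circ T^{t'}]^{(2)} .
\]
The simple sums are handled by \eqref{decay}, as $\beta>2$. For the double sums, put $j=l-t-k$. Then
\[
\hat T^l(\eta\circ T^t\otimes\eta\circ T^{t+k})=\hat T^{j}(\hat T^k\eta\otimes\eta).
\]
By \eqref{decay}, this is within $C(1+\max(j,k))^{1-\beta}$ of the constant $\int\eta\otimes\eta\circ T^k$ in $L^1$. These errors add up to $O(l^{1-c_1})$ for any $0<c_1<\min(1,\beta-2)$. The constant of index $k$ is $O(k^{1-\beta})$, and it appears $(l-k)_+$ times. Replacing this multiplicity by $l$ also costs $O(l^{1-c_1})$.
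\end{proof}

\begin{proof}[Proof of Theorem \ref{CLT}]
For a smooth function $f$, let $\norm f_*$ be the sum of $\norm f_{\rm Lip}$ and of the suprema of its derivatives of order at most $3$ along a basis of right invariant vector fields of $(\gn,*)$. It is enough to prove the theorem with $\norm f_*$ in place of $\norm f_{\rm Lip}$. Indeed, a Lipschitz function can be cut off at distance $n^{c'}$ and mollified at scale $n^{-c'}$. The result has norm $\norm\cdot_*$ at most $Cn^{Cc'}\norm f_{\rm Lip}$. By Lemma \ref{maximal} and the finiteness of the moments of $W_1$, both expectations change by at most a negative power of $n$ times $\norm f_{\rm Lip}$. One then takes $c'$ small. We thus assume that $\norm f_*\leq1$.

Cut $[0,n)$ at times $0=t_0<\dots<t_J=n$, with $J=\lfloor n^{1/(4r)}\rfloor$ and $l_j=t_j-t_{j-1}\asymp n/J$. Put $Y_j=\delta_{1/\sqrt n}\psi_{l_j}\circ T^{t_{j-1}}$. By Lemma \ref{maximal},
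\begin{equation}
\label{Yj}
\int|Y_j|^q\dd m\leq C(\log n/J)^{q/2}.
\end{equation}
Hence all the $|Y_j|$ are at most $1$, outside a set of measure $O(n^{-c})$. The element $\delta_{1/\sqrt n}\psi_n$ is the product of the $Y_j$ for the law $\cdot_{1/\sqrt n}$. This product is a sum of $O(J^r)$ iterated brackets, and the bracket of this law is within $O(n^{-1/2})$ of the graded one. We may therefore replace $\delta_{1/\sqrt n}\psi_n$ by $Y_1*\dots*Y_J$, with an error $O(n^{-c})$.

Removing $Y_1$ from the product costs $O(n^{-c})$, by \eqref{Yj}. The remaining integrand is $u$ times a bounded function of $T^{t_1}$. By \eqref{decay}, we may replace $u$ by $\int u$, and then put $Y_1$ back. We can thus assume that $u=1$.

For $t\leq1$, put $f_t(x)=\E f(W_t*x)$. Since $\Ad(W_t)$ has bounded moments of all orders, the right invariant derivatives of $f_t$ of order at most $3$ are uniformly bounded. Let $\partial_y$ be the right invariant vector field generated by $y$. Taylor's formula gives
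\begin{equation}
\label{taylor}
f_t(y*x)=f_t(x)+\partial_{y^{(1)}+y^{(2)}}f_t(x)+\tfrac12\partial_{y^{(1)}}^2f_t(x)+O(|y|^q).
\end{equation}
Indeed, the remainder is $O(|y|^3)$ for $|y|\leq1$, and $O(|y|^2)$ for $|y|\geq1$.

Define
\[
A_j=\int f_{t_j/n}(Y_{j+1}*\dots*Y_J)\cdot v\circ T^n\dd m .
\]
We have to estimate $A_0-A_J$. Let $x=Y_{j+1}*\dots*Y_J$, $t=t_{j-1}/n$ and $\theta=l_j/n$. Then $A_{j-1}-A_j$ is the integral of $\bigl(f_t(Y_j*x)-\E f_t(W_\theta*x)\bigr)\,v\circ T^n$. Both $x$ and $v\circ T^n$ are functions of $T^{t_j}$. The diffusion satisfies
\[
\E W_\theta^{(1)}=0,\quad\E\,W_\theta^{(1)}\otimes W_\theta^{(1)}=\theta\Sigma,\quad\E W_\theta^{(2)}=\theta\mathbf b,\quad\E|W_\theta|^q=O(\theta^{q/2}).
\]
By \eqref{taylor}, \eqref{Yj} and Lemma \ref{twomoments},
\[
|A_{j-1}-A_j|\leq C\left(n^{-1/2}+l_j^{1-c_1}/n+(\log n/J)^{q/2}\right).
\]
The sum of these $J$ terms is $O(n^{-c})$.
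\end{proof}

\section{Proof of the local limit theorem}
\label{sec_LLT}

We first check that $\Sigma$ is nondegenerate. Otherwise, there is a nonzero linear form $\zeta$ on $V_1$ such that $\zeta(\eta)$ has zero asymptotic variance. It is then a measurable coboundary \cite[Theorem 1.1]{Gou}. By the proof of \cite[Proposition 5.1]{Gou}, $e^{it\zeta(\eta)}=\omega\circ T/\omega$ for a continuous $\omega$, for every $t$. As $\iota(G)$ is cocompact, the character $g\mapsto e^{it\zeta(g^{(1)})}$ is nontrivial for some $t$. This contradicts the aperiodicity.

The generator of $(W_t)$ is therefore a sub-Laplacian with a drift in the derived algebra. Its heat kernel is smooth, and has Gaussian upper and lower bounds \cite{Al2}. In particular, the density $p$ of $W_1$ is continuous, positive, and tends to $0$ at infinity.

\begin{lem}
\label{meso}
If $\alpha$ is small enough, then $n^{D/2}I_n(g)-p(\delta_{1/\sqrt n}g)\int u\int v$ tends to $0$, uniformly in $g\in G$.
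\end{lem}

\begin{proof}
Put $\bar g=\delta_{1/\sqrt n}g$. We have $n^{D/2}\Phi_\rho(g\psi_n^{-1})=f(\delta_{1/\sqrt n}\psi_n)$, where
\[
f(y)=n^{D\alpha}\,\Phi\bigl(\delta_{n^\alpha}(\bar g\cdot_{1/\sqrt n}y^{-1})\bigr).
\]
This is a probability density on $\gn$. On its support, $1+|y|$ is comparable to $1+|\bar g|$, by \eqref{triangle}. If $\bar g$ stays in a compact set, this support is within $o(1)$ of $\bar g$. As $p$ is continuous and tends to $0$ at infinity, it follows that $\int fp-p(\bar g)\to0$ uniformly in $g$.

If $|\bar g|\leq n^{D\alpha}$, then $\norm f_{\rm Lip}\leq Cn^{C'\alpha}$, where $C'$ only depends on $G$. Theorem \ref{CLT} gives the result when $C'\alpha<c$. If $|\bar g|>n^{D\alpha}$, then Lemma \ref{maximal} gives $n^{D/2}I_n(g)\leq Cn^{D\alpha}(\log n)^{q/2}n^{-qD\alpha}$. This tends to $0$, and so does $p(\bar g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LLT}]
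By linearity, we may assume that $u$, $v$ and $F$ are nonnegative. Suppose first that $F$ has the form \eqref{defF}, with $F_1$ smooth. By Theorem \ref{key} and Lemma \ref{meso}, the upper limit of the supremum in Theorem \ref{LLT} is at most
\[
\sup p\int u\int v\int_G(F^+-F^-).
\]
This tends to $0$ with $\epsilon$, so the theorem holds for such $F$.

For every compact set $Q$, some function of this form dominates $1_Q$. Hence
\begin{equation}
\label{upper}
\sup_{g\in G}m\{\psi_n\in Qg\}\leq Cn^{-D/2}.
\end{equation}
Any nonnegative $F\in C_c(G)$ is a uniform limit of functions \eqref{defF} supported in a fixed compact set: take $F_2=F$, and for $F_1$ an approximate identity. With \eqref{upper}, this proves the theorem.
\end{proof}

\section{Geodesic flows}
\label{sec_geod}

We now prove Theorem \ref{geod}. By Gromov's theorem \cite{Gro}, $\Gamma$ has a normal nilpotent subgroup $\Gamma'$ of finite index. Let $\boM'=\hat\boM/\Gamma'$. Each geodesic counted by $\pi(t)$ has exactly $[\Gamma:\Gamma']$ lifts to $\boM'$, which are primitive and have the same length. The other primitive geodesics of $\boM'$ of length at most $t$ which lift to closed geodesics of $\hat\boM$ cover geodesics of $\boM$ of length at most $t/2$. There are $O(e^{ht/2})$ of them. We can thus assume that $\Gamma$ is nilpotent. Its growth degree is then the number $D$ of Section 1.2 \cite{Gui}.

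\subsection{Coding}

We use the following classical facts \cite{Bow,PP}. The geodesic flow of $\boM$ is a finite-to-one factor of the suspension of a transitive subshift of finite type $(\Omega,\sigma)$, under a positive H\"older roof $\ell$. The coding is a bijection between primitive closed orbits of length at most $t$, and preserves their lengths, up to $O(e^{h't})$ exceptions with $h'<h$. Choosing lifts of the Markov sections, we get a function $\vartheta:\Omega\to\Gamma$ of $x_0$ and $x_1$ such that the flow on the cover is coded by $(x,\gamma)\mapsto(\sigma x,\gamma\vartheta(x))$. The Liouville measure and the measure of maximal entropy correspond to Gibbs measures $m$ on $\Omega$. For the second one, the potential is $-h\ell$ and has zero pressure. Both measures are invariant under the flip of the tangent vectors. Their asymptotic cycles vanish, so that $\vartheta$ is centered.

We make one modification of this coding. The number of periodic orbits of $\sigma$ grows exponentially, while the abelianization of $\Gamma$ has polynomial growth. Hence there are two distinct primitive periodic orbits with the same period and the same class in this abelianization. Choose a cylinder which is visited once by the first orbit and never by the second one. Recode so that this cylinder is a symbol, and split this symbol into two consecutive ones, sharing the roof between them. The flow is unchanged, but the symbolic periods of the two orbits now differ by $1$. In particular, $\sigma$ is mixing.

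Adding a H\"older coboundary to $\ell$, we may assume that it only depends on the coordinates $x_j$ with $j\geq0$. It may no longer be positive, but its Birkhoff sums satisfy $cn-C\leq\ell_n\leq Cn$. Put
\[
\bar\ell=\int\ell\dd m,\qquad G=\Gamma\times\R,\qquad\psi=(\vartheta,\ell-\bar\ell).
\]
The dimension associated to $G$ is $D+1$. The first return map of the one-sided shift to a symbol defines a Young tower with exponential tails, which projects to $(\sigma,m)$. H\"older functions lift to $C_\tau$ for $\tau$ close to $1$.

\begin{lem}
The lift of $\psi$ to this tower is aperiodic.
\end{lem}

\begin{proof}
Assume that the relation defining periodicity holds for a character $(\gamma,s)\mapsto\chi(\gamma)e^{i\kappa s}$. There is then $z\in S^1$ such that
\begin{equation}
\label{periodicdata}
\chi(\vartheta_n(x))e^{i\kappa\ell_n(x)}=z^n
\end{equation}
whenever $\sigma^nx=x$ and the orbit of $x$ visits the base. This extends to any periodic orbit: compare two orbits through the base which wind $k$ and $k+1$ times around it, and let $k\to\infty$. By the Liv\v sic theorem, $\chi(\vartheta)e^{i\kappa\ell}$ is cohomologous to $z$ on $\Omega$, with a continuous transfer function.

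For $x,y\in\Omega$ with $x_0=y_0$, let $x'$ and $y'$ be obtained by exchanging their pasts. The temporal distance is
\[
\mathcal T(x,y)=\sum_{j\in\Z}\bigl(\ell(\sigma^jx)+\ell(\sigma^jy)-\ell(\sigma^jx')-\ell(\sigma^jy')\bigr).
\]
Constants, coboundaries and functions of $x_0,x_1$ do not contribute to such an expression. Hence $e^{i\kappa\mathcal T}=1$. The geodesic flow is a contact flow, so $\mathcal T$ takes arbitrarily small nonzero values \cite[Appendix B]{Liv}. Thus $\kappa=0$.

Applying \eqref{periodicdata} to the two orbits chosen above, we get $z=1$. Therefore, $\chi$ is trivial on all the periodic orbits of $\sigma$. Every closed geodesic has an iterate which is coded by such an orbit, so $\chi$ has finite order. By the Chebotarev theorem for finite covers \cite{PP}, a nontrivial character of finite order differs from $1$ on a positive proportion of the closed geodesics. Hence $\chi$ is trivial.
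\end{proof}

\subsection{A renewal theorem}

Theorem \ref{LLT} applies to $\psi$. Write its density as $p(x,s)$, where $s\in\R$ is the last coordinate.

\begin{prop}
\label{renewal}
There is $C_0>0$ with the following property. Let $u,v$ be locally constant functions on the one-sided shift, $\gamma\in\Gamma$ and $F\in C_c(\R)$. Then, when $t\to+\infty$,
\[
t^{D/2}\sum_{n\geq0}\int u\cdot v\circ\sigma^n\cdot1_{\vartheta_n=\gamma}\,F(\ell_n-t)\dd m\to C_0\int u\int v\int F .
\]
Only the indices $n\asymp t$ contribute. For large $K$ and $t$, the terms with $|t-n\bar\ell|>K\sqrt t$ contribute $O(1/K)$ in absolute value.
\end{prop}

\begin{proof}
The bounds on $\ell_n$ show that only $n\asymp t$ contribute. Let $c_0$ be the Haar measure of a point of $\Gamma$. By Theorem \ref{LLT} with $g=(\gamma,t-n\bar\ell)$, the term of index $n$ is
\[
n^{-(D+1)/2}\left(c_0\,p\Bigl(0,\frac{t-n\bar\ell}{\sqrt n}\Bigr)\int u\int v\int F+o(1)\right).
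\]
The sum over $|t-n\bar\ell|\leq K\sqrt t$ is a Riemann sum. Letting $t$ and then $K$ tend to infinity, we get the announced limit with $C_0=c_0\,\bar\ell^{\,D/2-1}\int p(0,s)\dd s>0$, provided that the other terms are controlled.

For these terms, cut the itinerary of length $n$ into two halves. By the Gibbs property, we may treat the halves as independent. This costs a constant factor in the measure, a bounded error in $\ell_n$, and a bounded number of choices at the junction. On one of the halves, the Birkhoff sum of $\ell-\bar\ell$ has modulus at least $|t-n\bar\ell|/2-C$. By \eqref{moments}, this has probability $O(n/|t-n\bar\ell|^2)$. Given this half, the product of $\vartheta$ along the other one has a bounded number of possible values, and the sum of $\ell$ lies in a bounded interval. By \eqref{upper}, this has probability $O(n^{-(D+1)/2})$. The sum of these bounds over $|t-n\bar\ell|>K\sqrt t$ is $O(t^{-D/2}/K)$.
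\end{proof}

\subsection{Proof of Theorem \ref{geod}}

\begin{proof}[Proof of the counting result]
Take for $m$ the Gibbs measure of $-h\ell$, and fix $k\geq1$. Let $x$ be a point with $\sigma^nx=x$, and let $Q$ be its cylinder of length $k$. The cylinder of length $n+k$ around $x$ is contained in $Q\cap\sigma^{-n}Q$, and these cylinders form a partition of $Q\cap\sigma^{-n}Q$. Such a cylinder has measure $m(Q)e^{-h\ell_n(x)}(1+o_k(1))$, where $o_k(1)$ tends to $0$ with $1/k$, uniformly in $n$. On it, $\vartheta_n$ is constant and $\ell_n$ varies by $o_k(1)$.

Apply Proposition \ref{renewal} to $u=v=1_Q$, divide by $m(Q)$, and sum over $Q$. By the last assertion of the proposition, we may also insert the factor $t/(n\bar\ell)$ in the sum. Letting $k\to\infty$, we obtain
\[
t^{1+D/2}\sum_{n\geq1}\frac1n\sum_{\sigma^nx=x,\ \vartheta_n(x)=e}e^{-h\ell_n(x)}F(\ell_n(x)-t)\to C_0\bar\ell\int F
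\]
for nonnegative $F\in C_c(\R)$. By approximation from above and from below, this also holds for $F(s)=e^{hs}1_{(-1,0]}(s)$. A primitive orbit of period $n$ contains $n$ points. The orbits which are not primitive, and the exceptions in the coding, are exponentially fewer than $e^{ht}$. Hence
\[
\pi(t)-\pi(t-1)\sim C_0\bar\ell\,\frac{1-e^{-h}}h\,\frac{e^{ht}}{t^{1+D/2}} .
\]
Summing these increments gives the result, with $C=C_0\bar\ell/h$.
\end{proof}

\begin{proof}[Proof of the mixing result]
Up to a null set, $S\hat\boM$ is the quotient of $\Omega\times\Gamma\times\R$ by the map $\tilde\sigma(x,\gamma,s)=(\sigma x,\gamma\vartheta(x),s-\ell(x))$. The flow is the translation in $s$, and $\hat\mu$ is proportional to the product of $m$, the counting measure and $\dd s$. By a partition of unity, each function of $C_c(S\hat\boM)$ is the sum over the orbits of $\tilde\sigma$ of a function of $C_c(\Omega\times\Gamma\times\R)$.

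The latter can be approximated from above and from below by functions which involve finitely many coordinates of $x$. After composing with a power of $\tilde\sigma$, they only involve the coordinates $x_j$ with $j\geq0$. A second approximation reduces us to products $u(x)1_{\gamma=\gamma_1}A_1(s)$ and $v(x)1_{\gamma=\gamma_2}A_2(s)$, where $u$ and $v$ are locally constant on the one-sided shift. For large $t$, their correlation is the sum of Proposition \ref{renewal}, with $\gamma=\gamma_1^{-1}\gamma_2$ and $F(y)=\int A_1(s)A_2(s-y)\dd s$. As $\int F=\int A_1\int A_2$, this concludes the proof.
\end{proof}

\appendix

\section{Words in nilpotent groups}
\label{app}

We prove Proposition \ref{spreading}. Let $G_i$ be the closure of the $i$-th term of the lower central series of $G$, so that $G_{r+1}=\{e\}$. The group $\boA_i=G_i/G_{i+1}$ is abelian, and conjugations act trivially on it. The iterated commutator induces a continuous map $c_i:\boA_1^i\to\boA_i$, additive in each variable, whose values generate a dense subgroup. By assumption, $H$ generates a dense subgroup of $\boA_1$. Hence $c_i(H^i)$ generates a dense subgroup of $\boA_i$.

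\emph{First step.} The map $g\mapsto g^{(i)}$ induces a morphism $\pi_i:\boA_i\to V_i$. Let us show that it is proper and that its image spans $V_i$. The image of $\pi_1$ spans $V_1$ by cocompactness, and taking commutators gives the same property for all $i$. By descending induction, $\iota(G_i)$ is then cocompact in the $i$-th term of the lower central series of $N$. If $y\in G_i$ and $\pi_i(y)$ is bounded, we can thus multiply $y$ by an element of $G_{i+1}$ so that $\iota(y)$ becomes bounded. As $\iota$ is proper, so is $\pi_i$.

\emph{Second step.} We find $s_\nu^0\in H$ and $\epsilon'$ such that all the perturbed families $S=(s_\nu)$ have the two following properties, for every $i$ and with uniform constants.
\begin{itemize}
\item[(i)] For $y\in G_i$, there is a word $\lambda$ in $S$ of length at most $C(1+|y|)$, with value in $G_i$, such that $\lambda y\in(U_{\epsilon/r}\cap G_i)G_{i+1}$.
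\item[(ii)] For every integer $R\geq1$, there are $R^{i\dim V_i}$ words in $S$ of length at most $CR$, with values in $G_i$, whose images under $\pi_i$ are $c$-separated.
\end{itemize}
Choose $t_1,\dots,t_d\in c_i(H^i)$ whose images form a basis of $V_i$. They remain a basis, with uniform bounds, when the elements of $H$ involved are slightly perturbed. If $t=c_i(s_1,\dots,s_i)$ and $k=\sum_{j<i}k_jR^j$ with $0\leq k_j<R$, then
\[
kt=\sum_{j<i}c_i\bigl(s_1^{k_j},s_2^R,\dots,s_{j+1}^R,s_{j+2},\dots,s_i\bigr).
\]
Thus $\pm kt$ is represented by a word of length $O(R)$ with value in $G_i$. The combinations $\sum k_lt_l$ with $0\leq k_l<R^i$ give (ii).

For (i), note that $\|\pi_i(y)\|\leq|y|^i$. Since $\pi_i$ is proper, adding to $y$ a combination $\sum k_lt_l$ with $|k_l|\leq C(1+|y|)^i$ brings its class into a fixed compact set $Q\subset\boA_i$. Let $O$ be an open neighborhood of $0$ in $\boA_i$ such that $O+O$ is contained in the image of $U_{\epsilon/r}\cap G_i$. Cover $Q$ by finitely many sets $O-t'$, where each $t'$ is a finite sum of elements of $\pm c_i(H^i)$. If $\epsilon'$ is small, the perturbation moves each $t'$ by an element of $O$. Adding the appropriate perturbed $t'$ proves (i). We take for $(s_\nu^0)$ all the elements of $H$ used in this step, for all $i$.

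\emph{Third step: proof of} (S1). We construct words $\lambda_i$ and elements $v_i\in U_{i\epsilon/r}$ such that
\[
y_i:=\lambda_i\,(a^{-1}v_i\gamma a)^{-1}\in G_{i+1},
\]
starting from $\lambda_0=v_0=e$. Given $y_{i-1}\in G_i$, property (i) provides a word $\lambda$ and $v\in U_{\epsilon/r}\cap G_i$ with $\lambda y_{i-1}\in vG_{i+1}$. Put $\lambda_i=\lambda\lambda_{i-1}$ and $v_i=vv_{i-1}$. Then $y_i=\lambda y_{i-1}\,a^{-1}v^{-1}a$, which belongs to $G_{i+1}$. By \eqref{triangle} and \eqref{conj}, all the $|y_i|$ and all the lengths are $O(\rho^{1/r}L^{1-1/r})$. At the last step $y_r=e$, that is, $a\lambda_ra^{-1}=v_r\gamma$.

\emph{Fourth step: proof of} (S2). Take the $R^D$ products $\lambda_1\cdots\lambda_r$, where $\lambda_i$ is one of the words of (ii) in the $i$-th layer. Suppose that two of them, $\lambda$ and $\lambda'$, lie in $aU_1b$ and have the same first $i-1$ factors. Then $\lambda^{-1}\lambda'\in G_i\cap b^{-1}U_2b$. As $\pi_i$ is invariant under conjugation, $\pi_i(\lambda_i')-\pi_i(\lambda_i)$ is bounded independently of $a$ and $b$. By separation, there is a bounded number of choices for each factor, given the previous ones. \qed

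\end{document}
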